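\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pr}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{df}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Standard Multi-Bubbles are Stable\\ under Surface Diffusion Flow}
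\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Standard double bubbles are known to be stable under the surface diffusion flow for $C^{4+\alpha}$-perturbations that satisfy compatibility conditions. We prove that every standard $k$-bubble in $\R^n$, $1\le k\le n+1$, is exponentially stable under arbitrary small Lipschitz perturbations. To do so we construct the flow for clusters with quadruple and higher junctions. We also show that a stationary regular cluster is stable under volume preserving perturbations if and only if it locally minimizes perimeter. The stability proofs extend to a class of gradient flows containing the volume preserving mean curvature flow.
\end{abstract}

\section{Introduction}

A hypersurface moves by \emph{surface diffusion} if its normal velocity $V$ and its mean curvature $H=\dv_\Gamma\nu$ satisfy
\[
V=\Delta_\Gamma H .
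\]
With the junction conditions of Garcke and Novick-Cohen \cite{GNC}, this law decreases the perimeter of a cluster and keeps the volume of each cell. One therefore expects soap bubble clusters to attract nearby solutions. The basic examples are the standard $k$-bubbles in $\R^n$, which exist for $1\le k\le n+1$. Milman and Xu \cite{MX} showed that their second variation is non-negative for $n\ge3$. A recent preprint of Wang \cite{Wang}, which we do not use, shows that they minimize perimeter.

Dynamic stability has been proved for $k\le2$. Spheres were treated by Escher, Mayer and Simonett \cite{EMS}. Abels, Arab and Garcke \cite{AAG} proved exponential stability of standard planar double bubbles, and conjectured stability under all sufficiently smooth area preserving gradient flows. Garcke and G\"o\ss wein \cite{GG2} obtained stability and convergence for standard double bubbles in higher dimensions from a \L ojasiewicz--Simon inequality. In both papers the initial cluster is close to the double bubble in $C^{4+\alpha}$ and satisfies compatibility conditions at the junction.

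Already the triple bubble in $\R^3$ has points where four cells meet. The existence theory in \cite{GG1} excludes such points. For the mean curvature flow, too, the short-time existence theorem of Schulze and White \cite{SW} gives smooth solutions only in their absence, and Brakke flows otherwise. In this paper we prove the following.
\begin{enumerate}[\upshape (a)]
\item The surface diffusion flow can be started from every small Lipschitz perturbation of a regular cluster, with junctions of any order. The solution satisfies all junction conditions pointwise for $t>0$ (Theorem \ref{thm:local}).
\item For all $n\ge2$ and $1\le k\le n+1$, standard $k$-bubbles are exponentially stable under small Lipschitz perturbations. No compatibility condition is imposed, not even the angle condition (Theorem \ref{thm:main}).
\item A stationary regular cluster is stable under perturbations with the same volumes if and only if it is a local minimizer (Theorem \ref{thm:iff}). In particular all isoperimetric clusters in $\R^2$ and $\R^3$ are stable in this sense, whatever the number of bubbles.
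\item The conjecture of \cite{AAG} holds for all standard bubbles, if ``sufficiently smooth'' is read as hypothesis (H1) in Section \ref{sec:principle}. We check this hypothesis for the volume preserving mean curvature flow (Section \ref{sec:general}).
\end{enumerate}
As in \cite{AAG}, uniqueness is proved for the parameterized problem, and stability refers to its solution. Convergence takes place in $C^{1,\alpha}$. Spaces like $C^{4+\alpha}$ are unsuitable here, since the tetrahedral cone carries harmonic fields of degree $\pi/\arccos(-1/3)\approx1.64$.

Even in $C^{1,\alpha}$ there is an obstruction. The linearized angle conditions on the triple junctions that end at a quadruple point are linearly dependent there, so they cannot be given arbitrary right-hand sides. We avoid this by deforming the cluster with an ambient diffeomorphism. The angle condition and the flux condition then each say that one scalar function takes the same value on all sheets through a point. In this form every H\"older continuous right-hand side is allowed.

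Several ideas are borrowed. Scale invariant norms for Lipschitz data are in the spirit of Koch and Lamm \cite{KL}. Theorem \ref{thm:normal} is a discrete-time variant of the generalized principle of linearized stability of Pr\"uss, Simonett and Zacher \cite{PSZ}. Theorem \ref{thm:LS} uses the method of Simon \cite{Simon}, and (c) is an analogue of a finite-dimensional theorem of Absil and Kurdyka \cite{AK}. The weighted Bochner argument of Lemma \ref{lem:bochner} is due to Milman and Xu \cite{MX}; we include a proof because we need the case of equality. Nondegeneracy of double bubbles is known, see \cite{DiM,Zhang}.

\textit{Outline.} Section \ref{sec:geo} introduces clusters, the flow and its equilibria. In Section \ref{sec:pde} we turn the flow into a system on a fixed cluster and solve it for a short time. Section \ref{sec:principle} contains two abstract stability theorems, whose hypotheses are checked in Section \ref{sec:verify}. The main results follow in Section \ref{sec:main}. The linear estimates and a lemma on the initial perimeter are proved in the appendices.

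\section{The geometric setting}\label{sec:geo}

Throughout, $n\ge2$ and $m=n-1$. Let $2\le p\le n+1$ and let $a_1,\dots,a_p\in\R^n$ satisfy $\sum a_i=0$ and $|a_i-a_j|=1$ for $i\ne j$. Put
\[
C_i=\{x: x\cdot a_i>x\cdot a_j\text{ for all }j\neq i\},\qquad \bC=\R^n\setminus\textstyle\bigcup_i C_i .
\]
We call $\bC$ a \emph{model cone} with $p$ cells. Its \emph{spine} is $\{a_1,\dots,a_p\}^\perp$.

\begin{df}
Let $\Sigma\subset\R^n$ be compact and non-empty, and call the components of $\R^n\setminus\Sigma$ cells. We call $\Sigma$ a regular cluster of class $C^{1,\alpha}$ if for every $x\in\Sigma$ there is a $C^{1,\alpha}$-diffeomorphism $\Psi$ from a ball about $0$ onto a neighborhood of $x$ with the following properties: $\Psi(0)=x$, $D\Psi(0)=I$, the set $\Psi^{-1}(\Sigma)$ is the part of a model cone in the ball, and different $C_i$ are mapped into different cells.
\end{df}

There are finitely many bounded cells $\Omega_1,\dots,\Omega_k$ and one unbounded cell $\Omega_0$. The \emph{sheet} $\Sigma_{ij}$ consists of the points where only $\Omega_i$ and $\Omega_j$ meet. Its closure is a compact manifold with corners. Let $\nu_{ij}$ be its unit normal pointing into $\Omega_j$, and $\tau_{ij}$ its outer conormal. On a model cone $\nu_{ij}=a_j-a_i$. Along a \emph{triple junction} $\partial\Omega_i\cap\partial\Omega_j\cap\partial\Omega_l$ we number the pairs $ij,jl,li$ by $\iota=1,2,3$ modulo $3$. Then
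\begin{equation}\label{eq:normals}
\nu_1+\nu_2+\nu_3=0,\qquad \tau_\iota=(\nu_{\iota+1}-\nu_{\iota+2})/\sqrt3 .
\end{equation}

A \emph{field} is a family of functions $u_{ij}=-u_{ji}$ on the sheets. It is \emph{admissible} if $u_1+u_2+u_3=0$ on all triple junctions. We write $\cC^1$, $\cC^{1,\alpha}$, $\cH^1$ for the spaces of admissible fields of class $C^1$, $C^{1,\alpha}$, $H^1$ on each closed sheet. A continuous map $v=(v_0,\dots,v_k):\R^n\to\R^{k+1}$ gives the admissible field
\[
\hat v_{ij}=v_i-v_j .
\]
For $\lambda\in\R^k$ we define $\hat\lambda$ in the same way, with $\lambda_0=0$. Integrals over a cluster are sums over its sheets. The operators $\nabla,\dv,\Delta$ act along sheets, while $D$ is the derivative in $\R^n$.

We look for clusters $\Gamma(t)$ such that, for $t>0$,
\begin{equation}\label{eq:flow}
\left\{\begin{aligned}
&V=\Delta H&&\text{on each sheet},\\
&\Gamma(t)\text{ is a regular cluster},\\
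&H_1+H_2+H_3=0,\quad \partial_{\tau_1}H_1=\partial_{\tau_2}H_2=\partial_{\tau_3}H_3&&\text{on each triple junction}.
\end{aligned}\right.
\end{equation}
The second line contains the $120^\circ$ condition. For planar double bubbles this is the problem of \cite{AAG}, where the curvature has the opposite sign.

A \emph{solution} has the form $\Gamma(t)=\Phi_t(\Sigma)$, where $\Phi_t=\id+X(t)$, $\|DX(t)\|_\infty\le\frac12$, and $X$ is continuous up to $t=0$. For $t>0$ we require that $t\mapsto X(t)$ be locally $C^{7/8}$ with values in $C^1(\R^n)$ and $C^1$ with values in $C^0(\R^n)$. We also require that $t\mapsto H\circ\Phi_t\in\cC^1$ be continuous, that the open sheets and $H$ be $C^2$, and that \eqref{eq:flow} hold pointwise.

Let $P$ denote the total area of the sheets and $\Vol\in\R^k$ the volumes of the bounded cells. For $\phi\in C_c^\infty(\R^n;\R^{k+1})$ put $\Vol_\phi=\sum_i\int_{\Omega_i}\phi_i$.

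\begin{lem}\label{lem:energy}
Along a solution $\Vol$ is constant. For $t>0$ and $Z\in C^1(\R^n;\R^n)$,
\begin{gather}
\int_{\Gamma}\dv_\Gamma Z=\int_\Gamma H\,Z\cdot\nu,\label{eq:first}\\
\frac{dP}{dt}=\int_\Gamma HV=-\int_\Gamma|\nabla H|^2,\qquad
\frac{d\Vol_\phi}{dt}=\int_\Gamma\hat\phi V=-\int_\Gamma\nabla\hat\phi\cdot\nabla H .\label{eq:energy}
\end{gather}
\end{lem}

\begin{proof}
The divergence theorem holds on a closed sheet for continuous tangential vector fields with bounded distributional divergence: in a chart, translate into the orthant and mollify. The tangential projection has divergence $-H\nu$, and $\sum\tau_\iota=0$. This gives \eqref{eq:first}.

Perimeter is a smooth function of $X\in C^1$. Hence $P(t+h)-P(t)$ is its first variation in the direction $X(t+h)-X(t)$, up to $O(|h|^{7/4})$. By \eqref{eq:first}, $P'=\int HV$. The same argument applies to $\Vol_\phi$. When we integrate $V=\Delta H$ by parts, the junction terms cancel because $H$ and $\hat\phi$ are admissible. Finally, choose $\phi$ constant on a large ball. Then $\Vol$ is constant for $t>0$, and it is continuous at $t=0$.
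\end{proof}

\subsection{Equilibria}

\begin{lem}\label{lem:poincare}
For $u\in\cH^1$ we have $\min_{\lambda\in\R^k}\|u-\hat\lambda\|_{L^2}\le C\|\nabla u\|_{L^2}$.
\end{lem}

\begin{proof}
By compactness it suffices to show that $\nabla u=0$ implies $u=\hat\lambda$. In a chart any three cells meet, so there $u_{ij}=\lambda_i-\lambda_j$ for some constants. Hence $u\nu$ times the area measure of $\Sigma$ is locally a distributional gradient, and so it is a gradient on $\R^n$. Its potential is constant on each cell.
\end{proof}

By these two lemmas, the equilibria of \eqref{eq:flow} are the regular clusters with smooth open sheets and $H=\hat\lambda$ for some $\lambda\in\R^k$. We call them \emph{stationary}.

Consider the inverse stereographic projection
\[
y(x)=\frac1{\omega(x)}\Big(x,\frac{|x|^2-1}2\Big)\in\mathbb S^n,\qquad \omega(x)=\frac{1+|x|^2}2,\qquad |dy|=\frac{|dx|}\omega .
\]

\begin{df}
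Let $1\le k\le n+1$, and let $\bC\subset\R^{n+1}$ be a model cone with vectors $a_0,\dots,a_k$ and $e_{n+1}\in C_0$. The set $y^{-1}(\bC)$ and its images under similarities are called standard $k$-bubbles.
\end{df}

These are regular clusters with smooth charts. Their images under M\"obius maps close to the identity are again standard. Write $a_i=(c_i,\kappa_i)\in\R^n\times\R$, $\kappa_{ij}=\kappa_j-\kappa_i$ and $G_i=\omega\,a_i\cdot y$. The cells of $y^{-1}(\bC)$ are the sets $\{G_i>G_j\text{ for all }j\ne i\}$. Using $G_i=G_j$ and $|a_i-a_j|=1$, we find on $\Sigma_{ij}$, with induced metric $\mathrm g$,
\begin{equation}\label{eq:omega}
\nu_{ij}=D(G_j-G_i)=c_j-c_i+\kappa_{ij}x,\qquad \partial_{\nu_{ij}}\omega=\kappa_{ij}\omega,\qquad \nabla^2\omega=(1-\kappa_{ij}^2\omega)\,\mathrm g .
\end{equation}
In particular $H_{ij}=m\kappa_{ij}$, so standard bubbles are stationary.

\section{PDE formulation and linearization}\label{sec:pde}

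Fix $0<\alpha<\alpha_0$, where $\alpha_0=\alpha_0(n)\le\frac12$ is given by Lemma \ref{lem:flat}. Let $\Sigma$ be a regular cluster of class $C^{1,\alpha}$, not necessarily stationary. For functions on the closed sheets or on $\R^n$ we use the norms
\[
\|u\|_r=\|u\|_\infty+r^\alpha[u]_\alpha .
\]

\subsection{Parameterization of clusters}

\begin{lem}\label{lem:ext}
There is a linear operator $E$ from continuous admissible fields to maps $\R^n\to\R^{k+1}$ with support in a fixed compact set, such that $\widehat{Eu}=u$. It is bounded in $C^0$, $C^\alpha$, $C^1$ and $C^{1,\alpha}$. On a model cone, every sheetwise linear admissible field equals $\hat v$ for a linear map $v$.
\end{lem}

\begin{proof}
By charts and cut-off functions it suffices to treat a model cone. Put $v_1=0$, and suppose $v_1,\dots,v_{l-1}$ are constructed. In the coordinates $x\cdot(a_l-a_i)$, $i\ne l$, the set $\overline C_l$ is an orthant times the spine. On its $i$-th face, $i<l$, we must prescribe $v_l=g:=v_i-u_{il}$. These values agree where two faces meet, because $u$ is admissible. Let $\pi_A$ set the coordinates with indices in $A$ to zero. On $\overline C_l$ define
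\[
v_l=\sum_{\emptyset\ne A\subset\{1,\dots,l-1\}}(-1)^{|A|+1}g\circ\pi_A .
\]
This equals $g$ on the prescribed faces. Extend it to $\R^n$ by applying the reflection $v(s)=3v(-s)-2v(-2s)$, $s<0$, in each coordinate. Every step is bounded in the four norms and preserves linear functions.
\end{proof}

For $u\in\cC^1$ define $\sigma(u)_{ij}=\nu_{ij}\cdot D(v_i-v_j)$, where $v=Eu$. This family is \emph{even}, meaning $\sigma_{ij}=\sigma_{ji}$. We call an even family $b$ \emph{matched} if $b_1=b_2=b_3$ on all triple junctions.

\begin{lem}\label{lem:junction}
Let $b$ be even. Then $\sigma(u)-b$ is matched if and only if, on every triple junction,
\begin{equation}\label{eq:conormal}
\partial_{\tau_\iota}u_\iota+(b_{\iota+1}-b_{\iota+2})/\sqrt3\quad\text{is independent of }\iota .
\end{equation}
This remains true if $Eu$ is replaced by any $v\in C^1$ with $\hat v=u$.
\end{lem}

\begin{proof}
Let $\xi_\iota$ be the three gradients $D(v_i-v_j)$, so that $\sum\xi_\iota=0$. By \eqref{eq:normals},
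\[
\sqrt3(\tau_1\cdot\xi_1-\tau_2\cdot\xi_2)=-(\nu_1+2\nu_3)\cdot\xi_1-(\nu_2+2\nu_3)\cdot\xi_2=2\sigma_3-\sigma_1-\sigma_2 .
\]
Thus \eqref{eq:conormal} always holds with $\sigma$ in place of $b$. It therefore holds for $b$ exactly when the three cyclic differences of $\sigma-b$ coincide. Since their sum is zero, this means that they vanish.
\end{proof}

Let $\eps>0$ and let $\mathcal B$ be a large ball containing $\Sigma$ and the supports of all $Eu$. We choose polynomial vector fields $Z_0,\dots,Z_k$ and $N_{ij}=-N_{ji}$ such that
\begin{equation}\label{eq:Z}
|Z_l|\le2\ \text{ on }\mathcal B,\qquad |Z_l\cdot\nu-\hat e_l|+|N-\nu|\le\eps\ \text{ on }\Sigma .
\end{equation}
Here $e_0,\dots,e_k$ is the standard basis of $\R^{k+1}$. On a model cone $Z_l=-2a_l$ satisfies $Z_l\cdot\nu=\hat e_l$. A partition of unity and the Weierstrass theorem give \eqref{eq:Z} in general. Such fields were introduced by Milman and Neeman \cite{MN1}.

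Problem \eqref{eq:flow} is invariant under $(x,t)\mapsto(Rx,R^4t)$. So we may replace $\Sigma$ by $R\Sigma$, transporting $E$, $Z_l$ and $N$ by the change of variables $x\mapsto x/R$. We take $R$ so large that the seminorms $[\,\cdot\,]_\alpha$ of $\nu,Z_l,N$ are at most $\eps$. We require the same of the sum of the norms $\|\cdot\|_1$ on $R\mathcal B$ of all derivatives of positive order of $Z_l$ and $N$. In this section constants are independent of $\eps$ and $R$. This applies in particular to the bounds
\begin{equation}\label{eq:E}
\|Eu\|_r\le C\|u\|_r,\qquad \|DEu\|_r\le C(\|u\|_r+\|\nabla u\|_r)\qquad(r\le2).
\end{equation}

A small field $f$ now describes the cluster $(\id+\cT f)(\Sigma)$, where
\[
\cT f=\sum_l(Ef)_l\,Z_l .
\]
Put $Mf=\nu\cdot\cT f$. On $\Sigma$ we have
\begin{equation}\label{eq:M}
\|Mf-f\|_r\le C\eps\|f\|_r,\qquad \|(D\cT f)^{T}\nu-D\widehat{Ef}\|_r\le C\eps(\|f\|_r+\|\nabla f\|_r),
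\end{equation}
for $0\le r\le2$. For small $\eps$ it follows that $M$ is injective and $\|f\|_{\cC^1}\le C\|\cT f\|_{C^1}$. For a standard bubble the derivatives of $\nu$ are also small when $R$ is large. In that case $M$ is an isomorphism of $\cC^{1,\alpha}$.

\subsection{The nonlocal, nonlinear system}

We seek $X=Y+\cT f$, where the given vector field $Y(t)$ carries the initial value and $f(0)=0$. A second admissible field $w$ will be the mean curvature. With $\Phi=\id+X$, define on $\Sigma$
\[
\Theta=|D\Phi^{-T}\nu|,\quad \nu_X=\frac{D\Phi^{-T}\nu}\Theta,\quad J=\Theta\det D\Phi,\quad \Pi=I-\nu_X\otimes\nu_X,\quad B=J\,D\Phi^{-1}\Pi .
\]
Thus $\nu_X$ is the normal and $J$ the area element of $\Phi(\Sigma)$. The range of $B$ is tangent to $\Sigma$. Consider the system
\begin{equation}\label{eq:system}
\left\{\begin{aligned}
&J\,\nu_X\cdot\partial_tX=\dv(B\,D\Phi^{-T}\nabla w),\\
&J\,w\,\nu_X\cdot N(\Phi)=-\dv(B\,N(\Phi))+J\tr(\Pi\,DN(\Phi)),\\
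&\Theta\ \text{ and }\ \nu_X\cdot D\Phi^{-T}D\widehat{Ew}\ \text{ are matched}.
\end{aligned}\right.
\end{equation}
The two equations are meant in the sense of distributions on each open sheet.

Let $1\le T\le2$. For $d=0,1,2,3$ let $\cY_d$ be the space of functions with finite norm
\[
\sup_{0<t\le T}t^{d/4}\|u(t)\|_{t^{1/4}}+\sup_{0<t/2\le s<t\le T}t^{7/8}(t-s)^{d/4-7/8}\,\|u(t)-u(s)\|_{(t-s)^{1/4}} .
\]
The product rule shows that $\cY_0$ is a Banach algebra and $\cY_0\cY_d\subset\cY_d$. Also $\cY_d\subset\cY_{d+1}$. We use the following spaces with their natural norms:
\begin{align*}
\mathbb E&=\{(f,w)\text{ admissible}:\ f,\nabla f\in\cY_0,\ w\in\cY_1,\ \nabla w\in\cY_2,\ \partial_tf\in\cY_3\},\\
\mathbb G&=\{Y:(0,T]\times\R^n\to\R^n:\ Y,DY\in\cY_0,\ \partial_tY\in\cY_3\}.
\end{align*}
The values $f(0)$ and $Y(0)$ exist as uniform limits. Let $\mathbb E_0=\{(f,w)\in\mathbb E:f(0)=0\}$. By \eqref{eq:E}, $(f,w)\mapsto\cT f$ is bounded from $\mathbb E$ to $\mathbb G$.

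\begin{lem}
If $(f,w)\in\mathbb E$ and $Y\in\mathbb G$ are small and satisfy \eqref{eq:system}, then $\Gamma(t)=\Phi_t(\Sigma)$ solves \eqref{eq:flow}, and $w=H\circ\Phi$.
\end{lem}

\begin{proof}
Suppose the tangent cone of $\Sigma$ at $x$ is given by vectors $a_i$. Then that of $\Gamma(t)$ at $\Phi_t(x)$ is given by the vectors $D\Phi^{-T}a_i$. Their mutual distances $\Theta_{ij}(x)$ are all equal, as $\Theta$ is matched. So $\Gamma(t)$ is regular.

Regard $w$ as a function on $\Gamma$. The second equation says that $\int_\Gamma\dv_\Gamma(\varphi N)=\int_\Gamma w\varphi\,N\cdot\nu_X$ for test functions $\varphi$ on an open sheet. In smooth local coordinates in which $N$ is a coordinate field, the sheet is a $C^{1,\alpha}$-graph. The identity is then the weak form of the prescribed mean curvature equation. By interior regularity the open sheet is $C^{2,\alpha}$ and $H=w$. The first equation now reads $V=\Delta H$, so $H$ is $C^{2,\alpha}$ on open sheets. The flux condition follows from Lemma \ref{lem:junction} on $\Gamma(t)$, with $v=(Ew)\circ\Phi^{-1}$ and $b=0$.
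\end{proof}

\subsection{The linear problem and short-time existence}

The principal part of \eqref{eq:system} is
\begin{equation}\label{eq:linear}
\left\{\begin{aligned}
\partial_tf-\Delta w&=\dv G+g,&&\sigma(w)-b'\text{ is matched},\\
-\Delta f-w&=\dv F+h,&&\sigma(f)-b\text{ is matched}.
\end{aligned}\right.
\end{equation}
Here $g,h$ are fields, $F,G$ are fields with values tangent to the sheets, and $b,b'$ are even. No junction condition is imposed on these data. Let $\mathbb F$ be the space of data with $F,b\in\cY_0$, $h\in\cY_1$, $G,b'\in\cY_2$ and $g\in\cY_3$. The next two results are proved in Appendices \ref{app:elliptic} and \ref{app:parabolic}.

\begin{pr}\label{pr:elliptic}
Let $|\zeta|\ge1$, $|\arg\zeta|\le7\pi/8$ and $\rho=|\zeta|^{-1/2}$. For $F,b\in C^\alpha$ and bounded $h$, there is exactly one $u\in\cC^{1,\alpha}$ such that $\zeta u-\Delta u=\dv F+h$ and $\sigma(u)-b$ is matched. Moreover
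\[
\rho^{-1}\|u\|_\rho+\|\nabla u\|_\rho\le C(\|F\|_\rho+\|b\|_\rho+\rho\|h\|_\infty).
\]
\end{pr}

\begin{pr}\label{pr:parabolic}
For all data in $\mathbb F$, problem \eqref{eq:linear} has exactly one solution in $\mathbb E_0$. The solution operator $\mathbb F\to\mathbb E_0$ is bounded uniformly in $R$ and $T$.
\end{pr}

\begin{theo}\label{thm:local}
There are $\eta,\eta'>0$ such that the following holds if $\eps$ is small and $R$ is large. For every $Y\in\mathbb G$ with $\|Y\|<\eta'$, system \eqref{eq:system} has exactly one solution $(f,w)\in\mathbb E_0$ of norm at most $\eta$. This solution has norm at most $\eta/2$ and depends analytically on $Y$.

In particular, \eqref{eq:flow} has a solution on $[0,2]$ with $X(0)=X_0$ for every small $X_0\in W^{1,\infty}(\R^n;\R^n)$.
\end{theo}

\begin{proof}
System \eqref{eq:system} is \eqref{eq:linear} with the data $\mathcal N(f,w,Y)$ given by
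\begin{align*}
F&=B\,N(\Phi)-\nabla f,& G&=B\,D\Phi^{-T}\nabla w-\nabla w,\\
b&=\sigma(f)+\Theta-1,& b'&=\sigma(w)-\nu_X\cdot D\Phi^{-T}D\widehat{Ew},\\
h&=(J\nu_X\cdot N(\Phi)-1)w-J\tr(\Pi\,DN(\Phi)),& g&=\partial_tf-J\nu_X\cdot\partial_tX .
\end{align*}
The coefficients are convergent power series in $X$ and $DX$ in the algebra $\cY_0$. Hence $\mathcal N:\mathbb E_0\times\mathbb G\to\mathbb F$ is analytic on a ball about the origin. The radius of this ball and the bounds for the first two derivatives do not depend on $\eps$ and $R$.

At the origin, $F$ is the tangential part of $N$, $h=-\dv_\Sigma N$, and the other data vanish. So $\|\mathcal N(0)\|\le C\eps$.

We claim that also $\|\partial_{(f,w)}\mathcal N(0)\|\le C\eps$. Up to errors of this size we may replace $N(\Phi)$ by $\nu$ and $DN$ by $0$. Then $h$, $G$ and $b'$ have derivative zero. The derivative of $B\nu$ in the direction $X$ is the tangential part of $DX^T\nu$, and that of $\Theta$ is $-\nu\cdot DX^T\nu$. The derivative of $g$ is $\partial_tf-M\partial_tf$. So the claim follows from \eqref{eq:M}.

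Compose $\mathcal N$ with the solution operator of Proposition \ref{pr:parabolic}. On the ball of radius $\eta$ the resulting map has Lipschitz constant at most $C(\eps+\eta+\eta')$. Its value at the center has norm at most $C(\eps+\eta')$. Choose $\eta$ small, and then $\eps,\eta'\ll\eta$. The contraction principle and the analytic implicit function theorem give the first part.

For the second part, let $\varrho_t$ be a smooth mollifier at scale $t^{1/4}$. Let $\chi$ be smooth with $\chi(0)=1$ and $\chi(t)=0$ for $t\ge\frac12$. Put
\begin{equation}\label{eq:Y}
Y(t)=\chi(t)\,\varrho_t*X_0 .
\end{equation}
For $i+j\ge1$ we have $|\partial_t^iD^jY|\le C_{ij}\,t^{(1-j)/4-i}\|X_0\|_{W^{1,\infty}}$. Hence $\|Y\|_{\mathbb G}\le C\|X_0\|_{W^{1,\infty}}$.
\end{proof}

From now on $\eps$ and $R$ are fixed.

\section{Two stability principles for gradient flows}\label{sec:principle}

Let $\Sigma$ be stationary, with $H=\hat\lambda^*$. We regard $P$, $\Vol$ and $\Vol_\phi$ as functions of small $f\in\cC^1$. The first two are analytic and the third is smooth. Let $\Lambda=P-\lambda^*\cdot\Vol$, so that $\Lambda'(0)=0$, and put
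\[
Q=\Lambda''(0),\qquad \cX_0=\{u\in\cC^{1,\alpha}:\Vol'(0)u=0\},\qquad |P'(f)|_*=\min_\lambda\|P'(f)-\lambda\cdot\Vol'(f)\|_{(\cC^1)^*}.
\]
We have $\Vol_\phi'(0)u=\int\hat\phi\,Mu$, so these functionals separate the points of $\cC^1$. Moreover $\Vol'(0)$ is surjective. Indeed, if $\lambda\ne0$, $|u|\le1$, and $u$ is close to the sign of $\hat\lambda$ in $L^1$, then $\int\hat\lambda\,Mu>0$ by \eqref{eq:M}.

We consider maps $S_t$, $0\le t\le2$, from a neighborhood of $0$ in $\cC^1$ to $\cC^1$. We write $S=S_1$ and assume the following.
\begin{itemize}
\item[(H1)] Near $0$ we have $S_0=\id$ and $S_tS_s=S_{s+t}$ for $s,t\le1$. Every small $f\in\cC^{1,\alpha}$ that describes a stationary cluster is fixed by all $S_t$. The maps $S_t$ are uniformly Lipschitz into $\cC^1$, and for $t\in[1,2]$ into $\cC^{1,\alpha}$. The map $S$ is continuously differentiable into $\cC^{1,\alpha}$.
\item[(H2)] Along each trajectory $f(t)=S_tf_0$ the volumes are constant. There is a continuous function $\cD\ge0$ on $[1,2]$ such that, for $1\le s\le t\le2$,
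\begin{gather*}
P(f(s))-P(f(t))\ge\int_s^t\cD^2,\qquad |P'(f(t))|_*\le C\cD(t),\\
|\Vol_\phi(f(t))-\Vol_\phi(f(s))|\le C_\phi\int_s^t\cD ,
\end{gather*}
with constants independent of the trajectory.
\end{itemize}
As long as a trajectory stays small we continue it by $f(j+t)=S_tS^jf_0$. Then $f(t+1)=Sf(t)$. Note that $L=S'(0)$ is compact on $\cC^{1,\alpha}$.

\begin{theo}\label{thm:normal}
Assume \emph{(H1)}, \emph{(H2)}, and that
\begin{enumerate}[\upshape (i)]
\item there is a finite-dimensional $C^1$-submanifold $\cE\ni0$ of $\cC^{1,\alpha}$ whose points describe stationary clusters,
\item $\Vol'(0)$ maps $T_0\cE$ onto $\R^k$,
\item $Q(u,u)\ge0$ for $u\in\cX_0$,
\item every $u\in\cX_0$ with $Q(u,u)=0$ lies in $T_0\cE$.
\end{enumerate}
Then the trajectory of every small $f_0\in\cC^1$ is global. There are $c,C>0$, independent of $f_0$, and $f_\infty\in\cE$ such that
\[
\sup_{t\ge0}\|f(t)\|_{\cC^1}+\sup_{t\ge1}e^{ct}\|f(t)-f_\infty\|_{\cC^{1,\alpha}}\le C\|f_0\|_{\cC^1}.
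\]
\end{theo}

\begin{proof}
The operator $L$ preserves $\cX_0$ and is the identity on $T_0\cE$. Let $\cK=\cX_0\cap T_0\cE$. Differentiating $P'=\lambda\cdot\Vol'$ along $\cE$ shows that $Q(\cK,\cX_0)=0$. Thus $Q$ is positive definite on $\cX_0/\cK$.

\emph{Step 1.} We claim that for $u\in\cX_0$,
\begin{equation}\label{eq:Qdec}
Q(L^2u,L^2u)\le Q(Lu,Lu),\quad\text{with equality only if }Lu\in\cK .
\end{equation}
Let $f_s(t)=S_t(su)$. Since volumes are preserved, as $s\to0$ we get
\[
\int_1^2\cD^2\le\Lambda(f_s(1))-\Lambda(f_s(2))=\tfrac12s^2\big(Q(Lu,Lu)-Q(L^2u,L^2u)\big)+o(s^2).
\]
This proves the inequality. In the case of equality there are $t_s\in[1,2]$ with $\cD(t_s)=o(s)$. The fields $f_s(t_s)/s$ are bounded in $\cC^{1,\alpha}$, so a subsequence converges in $\cC^1$. Its limit is $Lu$, because $\Vol_\phi(f_s(t_s))-\Vol_\phi(f_s(1))=o(s)$ for all $\phi$.

By (H2) there are $\lambda_s$ with $\Lambda'(f_s(t_s))=\lambda_s\cdot\Vol'(f_s(t_s))+o(s)$. Surjectivity of $\Vol'(0)$ gives $\lambda_s=O(s)$. Dividing by $s$, we see that $Q(Lu,\cdot)$ vanishes on $\cX_0$. Hence $Lu\in\cK$.

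\emph{Step 2.} By (ii), $\cC^{1,\alpha}/T_0\cE\cong\cX_0/\cK$. The compact operator induced by $L$ on this space has spectral radius less than $1$. Otherwise it has an eigenvalue $\mu$ with $|\mu|\ge1$ and a complex eigenvector $u\neq0$. The Hermitian extension of $Q$ then satisfies $Q(L^2u,L^2u)=|\mu|^2Q(Lu,Lu)$. Applying \eqref{eq:Qdec} to real and imaginary parts gives $Lu=0$ in the quotient, a contradiction.

\emph{Step 3.} Choose $j$ such that $L^j$ has norm at most $1/16$ on $\cC^{1,\alpha}/T_0\cE$. Let $f$ be small in $\cC^{1,\alpha}$, let $d=\dist(f,\cE)$, and take $e\in\cE$ with $\|f-e\|\le2d$. As $S^je=e$,
\[
S^jf=e+L^j(f-e)+o(d)=e+\xi+\xi'+o(d),
\]
where $\xi\in T_0\cE$, $\|\xi\|\le Cd$ and $\|\xi'\|\le d/4$. Since $\cE$ is $C^1$, we have $\dist(e+\xi,\cE)=o(d)$. Therefore, near $0$,
\[
\dist(S^jf,\cE)\le d/2,\qquad\|S^jf-f\|\le Cd .
\]
The iterates of $Sf_0$ under $S^j$ thus remain $O(\|f_0\|_{\cC^1})$ and converge geometrically to a point of $\cE$. The Lipschitz bounds in (H1) cover the intermediate times.
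\end{proof}

\begin{theo}\label{thm:LS}
Assume \emph{(H1)}, \emph{(H2)}, and that $S$ is analytic into $\cC^{1,\alpha}$. Consider trajectories with the same volumes as $\Sigma$.
\begin{enumerate}[\upshape (a)]
\item If such a trajectory stays sufficiently small in $\cC^1$ for all times, then $P(f(t))\to P(0)$.
\item Suppose that $0$ is a local minimizer of $P$ on $\cV=\{f\in\cC^{1,\alpha}:\Vol(f)=\Vol(0)\}$. Then for small $f_0$ the trajectory is global and converges in $\cC^{1,\alpha}$ to a fixed point of all $S_t$. Moreover $\sup_t\|f(t)\|_{\cC^1}\to0$ as $\|f_0\|_{\cC^1}\to0$.
\end{enumerate}
\end{theo}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $\cC^{1,\alpha}$.

\emph{Step 1.} There is $\theta\in(0,\frac12]$ such that, for small $f\in\cV$,
\begin{equation}\label{eq:LS}
|P(f)-P(0)|^{1-\theta}\le C\big(|P'(f)|_*+\|f-Sf\|\big).
\end{equation}
To see this, identify $\cV$ near $0$ with an open subset of $\cX_0$ by an analytic chart. The operator $I-L$ is Fredholm of index zero. So there is a finite rank operator $K$ such that $\Psi=\id-S+K$ is an analytic diffeomorphism near $0$. Put $g=\Psi^{-1}(Kf)$. Then $\|f-g\|\le C\|f-Sf\|$.

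The function $\wp=P\circ\Psi^{-1}$ is analytic near $0$ on the finite-dimensional range of $K$. By \L ojasiewicz's inequality \cite{Loj}, $|\wp-\wp(0)|^{1-\theta}\le C|D\wp|$ near $0$ for some $\theta\in(0,\frac12]$. With $\ell=|P'(f)|_*+\|f-Sf\|$, this gives $|P(g)-P(0)|^{1-\theta}\le C\ell$. Taylor's formula gives $|P(f)-P(g)|\le C\ell^2$, and \eqref{eq:LS} follows.

\emph{Step 2.} The unit ball of $\cC^{1,\alpha}$ is compact in $\cC^1$, and the functionals $\Vol'_\phi(0)$ separate points. Hence for each $\gamma>0$ there are finitely many $\phi$ with $\|u\|_{\cC^1}\le\gamma\|u\|+C_\gamma\sum_\phi|\Vol_\phi'(0)u|$. For small $f,g$ it follows that
\[
\|f-g\|_{\cC^1}\le2\gamma\|f-g\|+2C_\gamma\sum_\phi|\Vol_\phi(f)-\Vol_\phi(g)| .
\]
For $j\ge1$ let $d_j$ be the diameter of $f([j,j+1])$ in $\cC^{1,\alpha}$. Put $e_j=P(f(j))-P(0)$ and $q_j=(e_j-e_{j+1})^{1/2}$. If $\gamma$ is small, (H1) and (H2) give
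\begin{equation}\label{eq:rec}
d_{j+1}\le\tfrac12d_j+Cq_j
\end{equation}
whenever $f(j)$ is small. Choose $t_j\in[j,j+1]$ with $\cD(t_j)\le q_j$. Since $\|f(t_j)-Sf(t_j)\|\le d_j+d_{j+1}$, Step 1 gives
\begin{equation}\label{eq:LSj}
|P(f(t_j))-P(0)|^{1-\theta}\le C(q_j+d_j).
\end{equation}
In case (a) we have $q_j\to0$, hence $d_j\to0$. The assertion follows from \eqref{eq:LSj} and the monotonicity of $P$.

\emph{Step 3.} In case (b) we have $e_j\ge0$ as long as the trajectory is small. Then \eqref{eq:LSj} yields $e_j^{1-\theta}\le C(q_j+d_j)$. By concavity,
\[
q_j^2\le\theta^{-1}e_j^{1-\theta}(e_j^\theta-e_{j+1}^\theta)\le C(q_j+d_j)(e_j^\theta-e_{j+1}^\theta).
\]
Young's inequality and \eqref{eq:rec} give $d_{j+1}\le\frac34d_j+C(e_j^\theta-e_{j+1}^\theta)$. Thus $\sum_jd_j\le4d_1+Ce_1^\theta$, where the sum extends as far as the trajectory is small. The right-hand side tends to zero with $f_0$. By induction the trajectory stays small for all times. It converges because $\sum d_j<\infty$, and its limit is fixed by continuity of $S_t$.
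\end{proof}

\section{Verifying the hypotheses of Theorems \ref{thm:normal} and \ref{thm:LS}}\label{sec:verify}

\subsection{General setting}\label{sec:semiflow}

Let $\Sigma$ be any stationary regular cluster. Since $R$ is large, the pair $(0,\hat\lambda^*)$ is the solution given by Theorem \ref{thm:local} for $Y=0$. For small $f_0\in\cC^1$ put $z(t)=\widehat{\varrho_t*Ef_0}$. As for \eqref{eq:Y}, we have $z(0)=f_0$ and $\|(z,0)\|_{\mathbb E}\le C\|f_0\|_{\cC^1}$. Let $(f,w)$ be the solution with $Y=\cT z$ and $T=2$, and define
\[
S_tf_0=z(t)+f(t).
\]

The Lipschitz bounds in (H1) and the analyticity of $S$ follow from Theorem \ref{thm:local}. Forward shifts in time do not increase the norms of $\cY_d$. So for $s\le1$ the shifted solution is, on $[0,1]$, close to $(0,\hat\lambda^*)$ in $\mathbb E$. Uniqueness with $T=1$ gives $S_{s+t}=S_tS_s$. If a small $f_0$ describes a stationary cluster with $H=\hat\lambda$, then $\lambda$ is close to $\lambda^*$, because $P'(f_0)=\lambda\cdot\Vol'(f_0)$. Uniqueness gives $S_tf_0=f_0$. This proves (H1).

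Hypothesis (H2) holds with $\cD=\|\nabla H\|_{L^2(\Gamma)}$. The first and third inequalities follow from \eqref{eq:energy}. The second follows from \eqref{eq:first} and Lemma \ref{lem:poincare}, applied to $w$.

Now let $X_0\in W^{1,\infty}$ be small, and take the solution with $Y$ as in \eqref{eq:Y}. It satisfies $X=\cT f$ for $t\ge\frac12$, and
\begin{equation}\label{eq:start}
\sup_{t\le2}\|X(t)\|_{W^{1,\infty}}+\sup_{1\le t\le2}\|f(t)\|_{\cC^{1,\alpha}}\le C\|X_0\|_{W^{1,\infty}} .
\end{equation}
By uniqueness $f(1+t)=S_tf(1)$ for $t\le1$. We continue it as the trajectory of $f(1)$ and call the result \emph{the solution starting from $X_0$}.

\subsection{The spectrum of the second variation}

For the rest of this section $\Sigma$ is a standard $k$-bubble. We use the second variation formula of Milman and Neeman \cite{MN1,MN2}, see also \cite[Section 1.2]{MX} and, for double bubbles, \cite{HMRR}. It states that the second variation of $P-\lambda^*\cdot\Vol$ along a smooth vector field $X$ is $I(X\cdot\nu,X\cdot\nu)$, where
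\[
I(f,f)=\int_\Sigma\big(|\nabla f|^2-m\kappa^2f^2\big)-\int_{\text{junctions}}\sum_\iota\frac{\kappa_{\iota+1}-\kappa_{\iota+2}}{\sqrt3}f_\iota^2 .
\]
Here $\kappa=\kappa_{ij}$ on $\Sigma_{ij}$, and the last integral is over all triple junctions. By density the formula holds for $X\in C^1$. Hence $Q(f,f)=I(Mf,Mf)$. Furthermore $f\in\cX_0$ exactly when $\int\hat\lambda\,Mf=0$ for all $\lambda$.

The next two lemmas are invariant under similarities, so we prove them for $\Sigma=y^{-1}(\bC)$.

\begin{lem}[cf.\ \cite{MX}]\label{lem:nonneg}
Let $f\in\cH^1$ satisfy $\int\hat\lambda f=0$ for all $\lambda$. Then $I(f,f)\ge0$.
\end{lem}

\begin{proof}
Write $f=\omega u$. Then $|\nabla f|^2=\omega^2|\nabla u|^2+\nabla\omega\cdot\nabla(\omega u^2)$. By \eqref{eq:normals} and \eqref{eq:omega},
\[
\Delta\omega+m\kappa^2\omega=m,\qquad \partial_{\tau_\iota}\omega=\omega(\kappa_{\iota+1}-\kappa_{\iota+2})/\sqrt3 .
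\]
Integration by parts gives $I(f,f)=\int\omega^2|\nabla u|^2-m\int\omega u^2$. We are led to the eigenvalue problem
\begin{equation}\label{eq:eigen}
\int_\Sigma\omega^2\nabla u\cdot\nabla\varphi=\mu\int_\Sigma\omega u\varphi\qquad\text{for all }\varphi\in\cH^1 .
\end{equation}
Its spectrum is discrete, and its eigenfunctions lie in $\cC^{1,\alpha}$ by Lemma \ref{lem:campanato}. Its kernel consists of the fields $\hat\lambda$. The constraint on $f$ says that $u$ is orthogonal to this kernel.

It remains to see that positive eigenvalues are at least $m$. For $n\ge3$ this is Lemma \ref{lem:bochner}(b). For $n=2$, standard bubbles minimize perimeter for their areas, by the isoperimetric inequality and \cite{Foisy,Wich}. Hence $Q\ge0$ on $\cX_0$. As $M$ is invertible, this excludes eigenvalues in $(0,m)$.
\end{proof}

\subsection{Null space of the second variation}

A \emph{M\"obius field} is the generator of a one-parameter group of M\"obius maps. On $\mathbb S^n$ these are the fields $c-(c\cdot y)y-Ay$, with $c\in\R^{n+1}$ and $A$ skew. Their normal components, transported to $y^{-1}(\bC)$, are
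\begin{equation}\label{eq:mobius}
f_{ij}=\omega\,(c-Ay)\cdot(a_j-a_i).
\end{equation}
With $A=0$ we obtain exactly the fields $\omega\hat\lambda$.

\begin{lem}\label{lem:null}
If $f$ is as in Lemma \ref{lem:nonneg} and $I(f,f)=0$, then $f$ is the normal component of a M\"obius field.
\end{lem}

\begin{proof}
The field $u=f/\omega$ solves \eqref{eq:eigen} with $\mu=m$. In particular its three conormal derivatives agree at each triple junction. By Lemma \ref{lem:bochner}(c), $\nabla^2f+\kappa^2f\,\mathrm g=0$. Each sheet is a connected piece of a sphere or hyperplane, so $f_{ij}$ is the restriction of an affine function of $x$. Since $1/\omega$ and $x/\omega$ are affine in $y$, we get $u_{ij}=\beta_{ij}+\xi_{ij}\cdot y$.

Let $\tilde\Delta$ be the Laplacian of the round metric on the sheets. Then $\tilde\Delta u+mu=m\beta$. By Lemma \ref{lem:bochner}(a) the constant field $\beta$ is admissible, so $\beta=\hat\lambda$.

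Thus $u-\beta$ extends to a sheetwise linear admissible field on $\bC$ with equal conormal derivatives. By Lemma \ref{lem:ext} it has the form $(\xi_i-\xi_j)\cdot y$. Let $U$ be the span of the $a_i$, and define a linear map $A_1:U\to\R^{n+1}$ by $A_1(a_j-a_i)=\xi_i-\xi_j$. By Lemma \ref{lem:junction}, the numbers $(a_j-a_i)\cdot A_1(a_j-a_i)$ have a common value $s$. A quadratic form on $U$ is determined by its values on the edges $a_j-a_i$. Hence $z\cdot(A_1-s)z=0$ on $U$, and $A_1-s$ extends to a skew map $A$ of $\R^{n+1}$. Since $(a_j-a_i)\cdot y=0$ on the sheet, we obtain $u_{ij}-\beta_{ij}=-Ay\cdot(a_j-a_i)$. So $f$ has the form \eqref{eq:mobius}.
\end{proof}

\subsection{Manifold of equilibria}

We use level set functions, as was done for planar double bubbles in \cite{AAG}.

\begin{lem}\label{lem:manifold}
There is a finite-dimensional smooth submanifold $\cE\ni0$ of $\cC^{1,\alpha}$ whose points describe standard $k$-bubbles, with
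\[
T_0\cE=\{M^{-1}(Z\cdot\nu):Z\text{ a M\"obius field}\}.
\]
Moreover $\Vol'(0)$ maps $T_0\cE$ onto $\R^k$.
\end{lem}

\begin{proof}
Transport and rescale the functions $G_i$ so that $D(G_j-G_i)=\nu_{ij}$ on $\Sigma_{ij}$. For a M\"obius map $g$ near the identity and $\Phi=\id+\cT f$, consider the equation
\[
\hat G\circ g^{-1}\circ\Phi=0\quad\text{in }\cC^{1,\alpha}.
\]
The left-hand side is smooth in $(g,f)$. Its derivative in $f$ at $(\id,0)$ is the isomorphism $-M$. So there is a smooth solution $f(g)$, whose derivative in the direction of a M\"obius field $Z$ is $M^{-1}(Z\cdot\nu)$. Restrict $g$ to a small submanifold complementary to the kernel of this derivative, and let $\cE$ be the image.

To identify these clusters, add the point $\infty$ to $\Omega_0$. By the equation, the connected set $g(\Omega_i)$ does not meet the boundary of $\Phi(\Omega_i)$. It does meet $\Phi(\Omega_i)$, so $g(\Omega_i)\subset\Phi(\Omega_i)$. This holds for all $i$. Hence the open set $\Phi(\Omega_i)$ misses the closure of $g(\Omega_j)$ for each $j\ne i$, and so $\Phi(\Omega_i)=g(\Omega_i)$.

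Finally, with $\omega$ transported to $\Sigma$, we have $u=M^{-1}(\omega\hat\lambda)\in T_0\cE$. For $\lambda\ne0$ this field satisfies $\lambda\cdot\Vol'(0)u=\int\omega\hat\lambda^2>0$, which proves surjectivity.
\end{proof}

\section{Standard multi-bubbles are stable}\label{sec:main}

Lemma \ref{lem:manifold} gives conditions (i) and (ii) of Theorem \ref{thm:normal}. Lemmas \ref{lem:nonneg} and \ref{lem:null} give (iii) and (iv). We apply the theorem to $f(1)$, use \eqref{eq:start}, and undo the dilation. This proves our main result.

\begin{theo}\label{thm:main}
Let $n\ge2$, $1\le k\le n+1$ and $0<\alpha<\alpha_0(n)$. For every standard $k$-bubble $\Sigma\subset\R^n$ there are $\delta,c,C>0$ with the following property. If $\|X_0\|_{W^{1,\infty}}<\delta$, then the solution $\Gamma(t)=(\id+X(t))(\Sigma)$ of \eqref{eq:flow} starting from $X_0$ exists for all $t\ge0$. There is a standard $k$-bubble $(\id+X_\infty)(\Sigma)$ with the volumes of $\Gamma(0)$ such that
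\[
\sup_{t\ge0}\|X(t)\|_{W^{1,\infty}}+\sup_{t\ge1}e^{ct}\|X(t)-X_\infty\|_{C^{1,\alpha}}\le C\|X_0\|_{W^{1,\infty}} .
\]
\end{theo}

\subsection{General clusters}

A stationary regular cluster $\Sigma$ is a \emph{local minimizer} if $P((\id+X)(\Sigma))\ge P(\Sigma)$ for all $X\in C_c^1$ of small $C^1$-norm that keep the volumes of the bounded cells. We call it \emph{stable for fixed volumes} if for each $\gamma>0$ there is $\delta>0$ with the following property: whenever $\|X_0\|_{W^{1,\infty}}<\delta$ and $X_0$ keeps these volumes, the solution starting from $X_0$ is global and $\sup_t\|X(t)\|_{W^{1,\infty}}<\gamma$.

\begin{theo}\label{thm:iff}
A stationary regular cluster $\Sigma\subset\R^n$ is stable for fixed volumes if and only if it is a local minimizer. In that case the solution starting from any small $X_0$ that keeps the volumes converges in $C^{1,\alpha}$ to a stationary regular cluster with the perimeter of $\Sigma$.
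\end{theo}

\begin{proof}
For a local minimizer, apply Theorem \ref{thm:LS} to $f(1)$ and use \eqref{eq:start}. The limit is fixed by the flow, hence stationary.

Suppose that $\Sigma$ is not a local minimizer. Then there are competitors $X_0$, arbitrarily small in $C^1$, with the same volumes and smaller perimeter. We may take them smooth: mollify, and restore the volumes with finitely many smooth vector fields, using that $\Vol'$ is surjective. By Lemmas \ref{lem:energy} and \ref{lem:initial},
\[
P(\Gamma(t))\le P(\Gamma(0))<P(\Sigma)\qquad\text{for all }t .
\]
By Theorem \ref{thm:LS}(a) and the bound $\|f\|_{\cC^1}\le C\|\cT f\|_{C^1}$, these solutions cannot stay in a fixed small neighborhood of $0$ for all times.
\end{proof}

Isoperimetric clusters in $\R^2$ consist of finitely many circular arcs or segments meeting in threes at $120^\circ$ \cite{Morgan}. In $\R^3$ they are bounded, their tangent cones are model cones, and they are locally $C^{1,\alpha}$-diffeomorphic to these cones; see Taylor \cite{Taylor} and \cite[Section 2]{LM}. In both cases they are regular clusters for small $\alpha$, whose cells are the components of the chambers. They are stationary local minimizers, and we obtain:

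\begin{cor}
Every isoperimetric cluster in $\R^2$ or $\R^3$ is stable for fixed volumes under the surface diffusion flow.
\end{cor}

\subsection{General volume preserving gradient flows}\label{sec:general}

Suppose that each cluster $\Gamma$ near $\Sigma$ carries an inner product on its volume preserving normal velocities. Assume that, uniformly in $\Gamma$,
\begin{equation}\label{eq:metric}
\Big|\int_\Gamma\hat\phi V\Big|\le C_\phi\|V\|_\Gamma,\qquad \|Z\cdot\nu\|_\Gamma\le C\|Z\|_{C^1}
\end{equation}
for all such velocities $V$ and $Z\cdot\nu$. The $L^2$ and $H^{-1}$ inner products are examples. Along the gradient flow of perimeter, $dP/dt=-\|V\|_\Gamma^2$, and the first variation of $P$ in a volume preserving direction $Z$ is $-\langle V,Z\cdot\nu\rangle_\Gamma$. We call the flow \emph{sufficiently smooth} if it satisfies (H1) and $\|V\|_\Gamma$ is continuous for $t>0$. With this meaning, the conjecture of \cite{AAG} is the case $n=k=2$ of the following statement.

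\begin{cor}\label{cor:conj}
The conclusion of Theorem \ref{thm:normal} holds at every standard bubble for every sufficiently smooth volume preserving gradient flow satisfying \eqref{eq:metric}.
\end{cor}

\begin{proof}
The number $|P'(f)|_*$ is the norm of $P'(f)$ on $\ker\Vol'(f)$. So \eqref{eq:metric} gives (H2) with $\cD=\|V\|_\Gamma$. Conditions (i)--(iv) do not involve the flow.
\end{proof}

Hypothesis (H1) has to be checked for each flow. We do this for the volume preserving mean curvature flow $V=\hat\lambda(t)-H$ of regular clusters, where $\lambda(t)\in\R^k$ is chosen to keep the volumes. Solutions are defined as before, except that $H$ need only be continuous on the closed sheets.

\begin{cor}
The existence statement of Theorem \ref{thm:local}, Theorem \ref{thm:main}, and the assertions of Theorem \ref{thm:iff} about local minimizers being stable with convergent solutions, all hold for the volume preserving mean curvature flow.
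\end{cor}

\begin{proof}
Replace $4$ by $2$ in the definitions of $\cY_0$, $\cY_1$ and $\varrho_t$. The unknown is $f$, with $f,\nabla f\in\cY_0$ and $\partial_tf\in\cY_1$, and $\mathbb G$ is changed in the same way. Put $V=\nu_X\cdot\partial_tX$ and $w=\hat\lambda-V$, where $\lambda$ is defined by
\begin{equation}\label{eq:lambda}
\int_\Sigma J\hat\lambda\,\nu_X\cdot Z_l(\Phi)=\int_\Sigma J\tr(\Pi\,DZ_l(\Phi))+\int_\Sigma JV\big(\nu_X\cdot Z_l(\Phi)-\hat e_l\big),\qquad 1\le l\le k .
\end{equation}
Divide by $P(\Sigma)$. The matrix of this linear system is then close to the normalized Gram matrix of the $\hat e_l$, which is invertible and independent of $R$. So $\lambda\in\cY_1$ is analytic in $X$, and its value and derivative at $0$ are $O(\eps)$.

We impose the second equation of \eqref{eq:system} and require $\Theta$ to be matched. With $F,h,b$ as before, this reads
\[
\partial_tf-\Delta f=\dv F+h+\hat\lambda+(\partial_tf-V),\qquad\sigma(f)-b\text{ is matched}.
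\]
The data and their derivatives in $f$ at the origin are $O(\eps)$. The linear problem is solved at the end of Appendix \ref{app:parabolic}. Hence the contraction argument of Theorem \ref{thm:local} applies.

As before, $\Gamma(t)$ is regular and $H=w$. Formula \eqref{eq:first} for $Z_l$ turns \eqref{eq:lambda} into $\int_\Gamma V\hat e_l=0$, so the volumes are constant. Then $dP/dt=\int HV=-\int V^2$. Section \ref{sec:semiflow} now applies with $\cD=\|V\|_{L^2}$, and we conclude by Theorems \ref{thm:normal} and \ref{thm:LS}.
\end{proof}

\appendix

\section{The proof of Proposition \ref{pr:elliptic}}\label{app:elliptic}

Let $\bC\subset\R^{d+2}$ be a model cone, with $d\ge1$. In the first lemma $\Sigma$ is one of two sets:
\begin{itemize}
\item the link $\bC\cap\mathbb S^{d+1}$, with $\omega=K=1$;
\item the standard bubble $y^{-1}(\bC)\subset\R^{d+1}$, with $\omega$ as in Section \ref{sec:geo} and $K=\kappa_{ij}^2$.
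\end{itemize}
In both cases the sheets have dimension $d$ and Ricci curvature $(d-1)K\mathrm g$, and $\nabla^2\omega=(1-K\omega)\mathrm g$. In the round metric $\tilde{\mathrm g}=\omega^{-2}\mathrm g$ the triple junctions are totally geodesic.

\begin{lem}\label{lem:bochner}
Let $u\neq0$ be a Lipschitz admissible solution of \eqref{eq:eigen} with $\mu>0$, and let $f=\omega u$.
\begin{enumerate}[\upshape (a)]
\item $\sum_\iota\tilde\Delta u_\iota=0$ at points where exactly three cells meet.
\item If $d\ge2$, then $\mu\ge d$.
\item If $\mu=d$, then $\nabla^2f+Kf\,\mathrm g=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Near a point where exactly three cells meet, pull the sheets back to one half ball. Then \eqref{eq:eigen} is a coercive system with smooth coefficients and a constant linear constraint on the boundary values. By the usual difference quotient argument, $u$ is smooth up to the junction. Its three conormal derivatives agree there.

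(a) The equation gives $\tilde\Delta u=-\mu\omega u-d\,\omega\nabla\omega\cdot\nabla u$. Let $\nabla'$ be the gradient along the junction. Then
\[
\sum_\iota\nabla\omega\cdot\nabla u_\iota=\nabla'\omega\cdot\nabla'\sum_\iota u_\iota+\partial_{\tau_1}u_1\sum_\iota\partial_{\tau_\iota}\omega=0 .
\]

(b), (c) Let $W=\omega^2\nabla u=\omega\nabla f-f\nabla\omega$. The equation $\dv W=-\mu f$ becomes
\begin{equation}\label{eq:jac}
\Delta f+dKf=(d-\mu)u .
\end{equation}
This proves (c) for $d=1$. Let $d\ge2$, and let $\mathsf A$ be the trace-free part of $\nabla^2f$. Commuting derivatives gives $\dv\mathsf A=\frac{d-1}d\nabla(\Delta f+dKf)$. The symmetric part of $\nabla W$ is $\omega\nabla^2f-f\nabla^2\omega$. Therefore
\begin{equation}\label{eq:bochner}
\dv(\mathsf AW)=\omega|\mathsf A|^2-\tfrac{d-1}d(\mu-d)\,\omega^2|\nabla u|^2 .
\end{equation}

We claim that $\sum_\iota\mathsf A_\iota(\tau_\iota,W_\iota)=0$ on triple junctions. Since $\nabla^2\omega$ is a multiple of $\mathrm g$, the tensor $\mathsf A$ is $\omega$ times the trace-free part of $\tilde\nabla^2u$. Let $e$ be tangent to the junction. Because the junction is totally geodesic for $\tilde{\mathrm g}$, we have $\mathsf A_\iota(\tau_\iota,e)=\partial_e(\omega\,\partial_{\tau_\iota}u_\iota)$, which does not depend on $\iota$. As $\sum\nabla'u_\iota=0$, the components of $W_\iota$ along the junction contribute nothing. For the same reason $\sum\tilde\nabla^2u_\iota(e,e)=0$. With (a) this gives $\sum\mathsf A_\iota(e,e)=0$, and hence $\sum\mathsf A_\iota(\tau_\iota,\tau_\iota)=0$. As $W_\iota\cdot\tau_\iota$ does not depend on $\iota$, the claim follows.

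The set where four or more cells meet has codimension at least two in the sheets. Let $\chi_\rho$ vanish within distance $\rho$ of this set and equal $1$ beyond distance $2\rho$, with $|\nabla\chi_\rho|\le C/\rho$. Then $\int|\nabla\chi_\rho|^2\le C$. Integrating \eqref{eq:bochner} against $\chi_\rho^2$ gives
\[
\int\chi_\rho^2\,\omega|\mathsf A|^2=\tfrac{d-1}d(\mu-d)\int\chi_\rho^2\,\omega^2|\nabla u|^2-2\int\chi_\rho\,\mathsf A(\nabla\chi_\rho,W).
\]
Since $W$ is bounded, Young's inequality shows that $\mathsf A\in L^2$. The last term is then at most $C\|\mathsf A\|_{L^2(\operatorname{supp}\nabla\chi_\rho)}$, which tends to zero. Hence $\mu\ge d$, and $\mu=d$ forces $\mathsf A=0$. With \eqref{eq:jac} this gives (c).
\end{proof}

We call an admissible $H^1$-field $v$ on a model cone \emph{harmonic} if $\int\nabla v\cdot\nabla\varphi=0$ for all compactly supported admissible $\varphi\in H^1$. Define the excess
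\[
\psi_v(x,r)=\sum_{\text{sheets }\mathsf S}\ \min_{\xi}\int_{\mathsf S\cap B_r(x)}|\nabla v-\xi|^2 .
\]

\begin{lem}\label{lem:flat}
There are $\alpha_0(n)\in(0,\frac12]$ and $C$ with the following property. If $\bC\subset\R^n$ is a model cone, $v$ is harmonic in $\bC\cap B_r(0)$ and $\rho\le r$, then
\[
\int_{B_\rho}(|v|^2+|\nabla v|^2)\le C\Big(\frac\rho r\Big)^m\int_{B_r}(|v|^2+|\nabla v|^2),\qquad \psi_v(0,\rho)\le C\Big(\frac\rho r\Big)^{m+2\alpha_0}\psi_v(0,r).
\]
\end{lem}

\begin{proof}
For $n=2$, $v$ is affine on each sheet and the assertion is clear. Let $n\ge3$. The Dirichlet form on admissible fields on the link has discrete spectrum. By separation of variables, $v$ is a series of harmonic \emph{modes} $|x|^\gamma\varphi(x/|x|)$ with $\gamma\ge0$, where $\varphi$ has eigenvalue $\gamma(\gamma+m-2)$. The other radial solutions have infinite energy. The modes are orthogonal on balls about $0$, and so are their gradients. This gives the first estimate. It also shows that $\rho^{-m}\int_{B_\rho}|\nabla v|^2$ is non-decreasing.

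We prove two claims by induction on the number $p$ of cells, for all $n$ at once:
\begin{itemize}
\item[(A$_p$)] modes with $\gamma\le1$ are affine on each sheet;
\item[(B$_p$)] if $v$ is harmonic in $\bC\cap B_\rho(x)$ and $x$ lies on a sheet, then $|\nabla v(x)|^2\le C\rho^{-m}\int_{B_\rho(x)}|\nabla v|^2$.
\end{itemize}
Both are classical for $p=2$, and obvious for $n=2$. Note that if $x$ has distance $s>0$ from the spine, then in $B_{cs}(x)$ the cone coincides with a model cone with $p-1$ cells. Here $c=c(n)\in(0,1)$.

\emph{Proof of} (A$_p$). Let $v$ be a mode with $\gamma\le1$. By difference quotients, its derivatives along the spine are harmonic. They are homogeneous of degree $\gamma-1$. So they vanish if $\gamma<1$, and they are constant on sheets if $\gamma=1$. After subtracting a sheetwise linear harmonic field, $v$ is invariant along the spine. We may thus assume $n=p-1$ and $\gamma>0$.

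For $p=3$ the sheets are rays and we are done. For $p\ge5$, the field $\varphi$ is Lipschitz by (B$_{p-1}$). Lemma \ref{lem:bochner} with $d=n-2$ gives $\gamma=1$ and $\nabla^2\varphi+\varphi\,\mathrm g=0$, so $v$ is sheetwise linear.

For $p=4$ the link is the complete graph on four vertices, with edges of length $\ell=\arccos(-\frac13)$. Let $\vartheta$ be the derivative of $\varphi_{ij}$ in the direction $x\times\nu_{ij}$. The junction conditions say that $\vartheta$ is continuous and that its outgoing derivatives sum to zero at each vertex. Also $\vartheta''+\gamma^2\vartheta=0$ and $0<\gamma\ell<\pi$. Hence the vertex values of $\vartheta$ are not all zero, and
\[
\sum_{z'\ne z}\vartheta(z')=3\cos(\gamma\ell)\,\vartheta(z)\quad\text{at each vertex }z .
\]
The adjacency matrix has eigenvalues $3$ and $-1$. This forces $\gamma=1$, and $v$ is sheetwise linear.

\emph{Proof of} (B$_p$). Let $z$ be the point of the spine nearest to $x$, and $s=|x-z|$. If $s\ge\rho/4$, use (B$_{p-1}$) directly. Otherwise (B$_{p-1}$) gives
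\[
|\nabla v(x)|^2\le Cs^{-m}\int_{B_{2s}(z)}|\nabla v|^2\le C\rho^{-m}\int_{B_{\rho/2}(z)}|\nabla v|^2 .
\]
The second inequality is the monotonicity of $\rho^{-m}\int_{B_\rho}|\nabla v|^2$. This monotonicity, and likewise the gradient part of the first estimate, use that no $\gamma$ lies in $(0,1)$. That is a consequence of (A$_p$), whose proof used neither of them. The induction is complete.

Finally, choose $\alpha_0\le\frac12$ so that no model cone in $\R^n$ has a mode with $1<\gamma<1+\alpha_0$. Scale to $r=1$. By (A$_p$), removing the modes with $\gamma\le1$ does not change the excess. The remaining gradient lies in a closed subspace of $L^2(\bC\cap B_1)$ whose elements $\xi$ satisfy $\int_{B_\rho}|\xi|^2\le\rho^{m+2\alpha_0}\int_{B_1}|\xi|^2$. This subspace meets the finite-dimensional space of sheetwise constant vector fields only in $0$. Hence $\int_{B_1}|\nabla v|^2\le C\psi_v(0,1)$ for the remaining part, and the second estimate follows.
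\end{proof}

Now let $\Sigma$ be a regular cluster. For data $F,b$ define
\[
\mathcal L(\varphi)=-\int_\Sigma F\cdot\nabla\varphi+\int_{\text{junctions}}\sum_\iota\Big(F_\iota\cdot\tau_\iota-\frac{b_{\iota+1}-b_{\iota+2}}{\sqrt3}\Big)\varphi_\iota .
\]

\begin{lem}\label{lem:campanato}
Let $\varpi\in C^1(\R^n)$ be positive, let $F,b\in C^\alpha$, and let $h$ and $c$ be bounded. If $u\in\cH^1$ satisfies
\[
\int_\Sigma\varpi\nabla u\cdot\nabla\varphi=\mathcal L(\varphi)+\int_\Sigma(h+cu)\varphi\qquad\text{for all }\varphi\in\cH^1,
\]
then $u\in\cC^{1,\alpha}$ and
\[
\|u\|_{\cC^{1,\alpha}}\le C\Big(\sup_x\|u\|_{H^1(\Sigma\cap B_1(x))}+\|F\|_1+\|b\|_1+\|h\|_\infty\Big).
\]
For $\varpi=1$ and $|c|\le1$, the constant can be taken the same for all dilates $R\Sigma$, $R\ge1$.
\end{lem}

\begin{proof}
Assume that the bracket is at most $1$. We work in a chart $\Psi$, on a model cone. There the coefficients of the left-hand side and of $\mathcal L$ are bounded in $C^\alpha$, uniformly under dilation. Put $\cA(x,r)=r^m+\int_{B_r(x)}(|u|^2+|\nabla u|^2)$. We show that for $\rho\le r\le r_0$,
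\begin{equation}\label{eq:decay}
\begin{aligned}
\cA(x,\rho)&\le C\big((\rho/r)^m+r^{2\alpha}\big)\cA(x,r),\\
\psi_u(x,\rho)&\le C(\rho/r)^{m+2\alpha_0}\psi_u(x,r)+Cr^{2\alpha}\cA(x,r).
\end{aligned}
\end{equation}

\emph{Step 1.} Suppose that in $B_r(x)$ the cone coincides with its tangent cone at $x$. Freeze the coefficients at $x$ and drop $h+cu$. The linear map $D\Psi(x)$ carries this frozen problem to the tangent cone of $\Sigma$ at $\Psi(x)$, which is a model cone. There it has constant $\varpi$, $F$ and $b$, and the terms with $F$ cancel.

The frozen problem has a linear solution. Indeed, the values of a quadratic form on the edges $\nu_{ij}=a_j-a_i$ of a simplex can be prescribed freely. Choose a symmetric matrix $A$ with $\nu_{ij}\cdot A\nu_{ij}=b_{ij}/\varpi$ and $|A|\le C$. By Lemma \ref{lem:junction}, the field $z\mapsto\nu_{ij}\cdot Az$ is a solution.

So in $B_r(x)$ we can write $u=u'+v+e$. Here $u'$ is this linear solution, $v$ solves the homogeneous frozen problem, and $e$ vanishes on $\partial B_r(x)$. Test the equation for $e$ with $\bar e$. The Poincar\'e inequality and the trace bound $\int_{\text{junctions}}|e|\le C\int|\nabla e|$ give
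\[
\int_{B_r(x)}(|\nabla e|^2+r^{-2}|e|^2)\le Cr^{2\alpha}\cA(x,r).
\]
Lemma \ref{lem:flat} applies to $v$ after the linear change of variables. This gives \eqref{eq:decay}.

\emph{Step 2.} Let $x$ be arbitrary. The estimates \eqref{eq:decay} are trivial if $r/\rho$ is bounded. If they hold for the pairs of radii $(\rho,s)$ and $(s,r)$, then they hold for $(\rho,r)$ with a larger constant.

Put $y_l=\max_ix\cdot a_i-x\cdot a_l$ and fix a large $\Lambda_0=\Lambda_0(n)$. Remove the $p$ intervals $(y_l/\Lambda_0,\Lambda_0y_l)$ from $[\rho,r]$. It suffices to treat a remaining interval $[s_1,s_2]$ with $s_2\ge4s_1$. Each $y_l$ is either at most $s_1/\Lambda_0$ or at least $\Lambda_0s_2$. Let $z$ be the point nearest to $x$ at which the numbers $z\cdot a_l$ agree for all $l$ of the first kind. Then $|z-x|\le s_1$, and in $B_{s_2}(z)$ the cone coincides with its tangent cone at $z$. Since
\[
B_{s_1}(x)\subset B_{2s_1}(z)\subset B_{s_2/2}(z)\subset B_{s_2}(x),
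\]
Step 1 gives \eqref{eq:decay} for $(s_1,s_2)$.

\emph{Step 3.} We use the iteration lemma \cite[Chapter III, Lemma 2.1]{Gia}. It states that a non-negative non-decreasing function with $\Xi(\rho)\le C((\rho/r)^{a}+\gamma)\Xi(r)+Cr^{a'}$ for $\rho\le r\le r_0$, where $0<a'<a$ and $\gamma$ is small, is $O(\rho^{a'})$. For small $r_0$ the first line of \eqref{eq:decay} gives $\cA\le C\rho^{m-\alpha}$. The second then gives $\psi_u\le C\rho^{m+\alpha}$. By Campanato's criterion on each sheet, $u$ and $\nabla u$ are bounded. So $\cA\le C\rho^m$, and the second line now gives $\psi_u\le C\rho^{m+2\alpha}$. Campanato's criterion completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:elliptic}]
After dilating by $1/\rho$ we may assume $|\zeta|=1$. By Lemma \ref{lem:junction} and the divergence theorem, $u\in\cC^{1,\alpha}$ is a solution exactly when
\[
\int_\Sigma(\nabla u\cdot\nabla\varphi+\zeta u\varphi)=\mathcal L(\varphi)+\int_\Sigma h\varphi\qquad\text{for all }\varphi\in\cH^1 .
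\]
The form is coercive after multiplication by $e^{-i\arg\zeta/2}$. So there is a unique weak solution. Test with $e^{-2\theta|x-x_0|}\bar u$ for a small fixed $\theta>0$. The trace inequality holds uniformly for all dilates, and the integrals of the weight over the sheets and junctions are uniformly bounded. Hence
\[
\|u\|_{H^1(\Sigma\cap B_1(x_0))}\le C(\|F\|_\infty+\|b\|_\infty+\|h\|_\infty).
\]
Now apply Lemma \ref{lem:campanato}.
\end{proof}

\section{The proof of Proposition \ref{pr:parabolic}}\label{app:parabolic}

\emph{Uniqueness.} For zero data, test both equations with an eigenfunction of the Dirichlet form on $\cH^1$, with eigenvalue $\mu$. The corresponding coefficient $c(t)$ of $f$ satisfies $c'=-\mu^2c$ and $c(0)=0$. So $f=0$, and then $w=0$.

\emph{The resolvent.} Group the data and unknowns as
\begin{gather*}
\mathsf F_0=(F,b),\quad \mathsf F_1=h,\quad \mathsf F_2=(G,b'),\quad \mathsf F_3=g,\\
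U_{-1}=f,\quad U_0=\nabla f,\quad U_1=w,\quad U_2=\nabla w,\quad U_3=\partial_tf .
\end{gather*}
Replace $\partial_t$ by a number $\lambda$ with $|\lambda|\ge1$ and $|\arg\lambda|\le3\pi/4$. For $u_\pm=w\pm i\sqrt\lambda f$ the system decouples into
\[
(\mp i\sqrt\lambda-\Delta)u_\pm=\dv(G\pm i\sqrt\lambda F)+g\pm i\sqrt\lambda h,\qquad \sigma(u_\pm)-(b'\pm i\sqrt\lambda b)\text{ matched}.
\]
By Proposition \ref{pr:elliptic} we get $U_d=\sum_{e=0}^3K_{de}(\lambda)\mathsf F_e$, where
\[
\|K_{de}(\lambda)\mathsf F\|_\rho\le C\rho^{e-d}\|\mathsf F\|_\rho,\qquad\rho=|\lambda|^{-1/4}.
\]
The operators $K_{de}$ are holomorphic, by the resolvent identity.

\emph{Dyadic pieces.} Extend the data by zero for $t\le0$, and by a cut-off times their value at $T$ for $t>T$. Multiply them by $e^{-2t}$, keeping the notation $\mathsf F_e$. We construct $e^{-2t}$ times the solution.

Let $\sum_{j\ge0}\chi_j=1$ be a standard dyadic partition of unity on $\R$, and put $\rho_j=2^{-j/4}$. Let $k^j_{de}$ be the inverse Fourier transform of $\xi\mapsto\chi_j(\xi)K_{de}(2+i\xi)$. By Cauchy's estimates and integration by parts, $k^j_{de}(t)$ and $2^{-j}\partial_tk^j_{de}(t)$ have operator norm at most
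\[
C\rho_j^{e-d}\,2^j(1+2^j|t|)^{-2}
\]
with respect to $\|\cdot\|_{\rho_j}$. For $j\ge1$ both have integral zero. Put $U_d^j=\sum_ek_{de}^j*\mathsf F_e$. We claim that for $t\le2$, with $t_+=\max(t,0)$,
\begin{equation}\label{eq:piece}
\|U^j_d(t)\|_{\rho_j}+2^{-j}\|\partial_tU_d^j(t)\|_{\rho_j}\le C\rho_j^{-d}(1+2^jt_+)^{-7/8},
\end{equation}
where we normalize the data to have norm $1$.

For $s>0$ we have $\rho_j^e\|\mathsf F_e(s)\|_{\rho_j}\le C(1+(2^js)^{-(e+\alpha)/4})$. Since $(e+\alpha)/4<1$, this proves \eqref{eq:piece} when $2^jt\le2$. If $2^jt>2$, then $j\ge1$, and we may replace $\mathsf F_e(s)$ by $\mathsf F_e(s)-\mathsf F_e(t)$ in the convolution. Write $z=2^j|s-t|$. For $|s-t|\le t/2$,
\[
\rho_j^e\|\mathsf F_e(s)-\mathsf F_e(t)\|_{\rho_j}\le C(2^jt)^{-7/8}\,z^{7/8-e/4}\max(1,z^{-\alpha/4}),
\]
which is integrable against $(1+z)^{-2}dz$. The region $|s-t|>t/2$ contributes at most $C\rho_j^{-d}(2^jt)^{-1}$, by the first bound. This proves \eqref{eq:piece}.

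\emph{Summation.} We use $(d+\alpha)/4<7/8$ for $d\le3$. Let $0\le d\le3$, $t/2\le s<t$ and $z_j=2^j(t-s)$. By \eqref{eq:piece},
\[
t^{7/8}(t-s)^{d/4-7/8}\sum_j\|U_d^j(t)-U_d^j(s)\|_{(t-s)^{1/4}}\le C\sum_j\min(z_j,z_j^{\alpha/4})\,z_j^{d/4-7/8}\le C .
\]
For $1\le d\le3$ we also get
\[
t^{d/4}\sum_j\|U_d^j(t)\|_{t^{1/4}}\le C\sum_j(2^jt)^{d/4}(1+2^jt)^{\alpha/4-7/8}\le C .
\]
For $d=0$ the same computation gives $t^{\alpha/4}\sum_j[U_0^j(t)]_\alpha\le C$. All five series converge in $C^\alpha$, locally uniformly in $t>0$. The dyadic partial sums of the data converge to the data locally uniformly in $t>0$. So, after multiplication by $e^{2t}$, the sums solve \eqref{eq:linear}.

It remains to bound $f$ and $\|\nabla f\|_\infty$. Since $\|U^j_{-1}\|_\infty\le C\rho_j$, the field $f$ is continuous across $t=0$. The data are integrable with values in $C^\alpha$ and vanish for $t<0$. The symbols are holomorphic and polynomially bounded for $\operatorname{Re}\lambda\ge2$. By the Paley--Wiener theorem, $f=0$ for $t\le0$. Integrating $\partial_tf\in\cY_3$ now gives $f\in\cY_0$ and $\|f(t)\|_\infty\le Ct^{1/4}$. Finally, the interpolation inequality
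\[
\|\nabla f\|_\infty\le C(r^{-1}\|f\|_\infty+r^\alpha[\nabla f]_\alpha),\qquad r=t^{1/4},
\]
bounds $\nabla f$. Thus $(f,w)\in\mathbb E_0$, with the asserted estimate. \qed

\medskip
\emph{The second order problem.} Consider $\partial_tf-\Delta f=\dv F+h$ with $\sigma(f)-b$ matched. Take $\mathsf F_0=(F,b)$, $\mathsf F_1=h$, and $(U_{-1},U_0,U_1)=(f,\nabla f,\partial_tf)$. Proposition \ref{pr:elliptic} with $\zeta=\lambda$ gives the bound on $K_{de}$ with $\rho=|\lambda|^{-1/2}$. Since $(d+\alpha)/2<7/8$ for $d\le1$, the proof above applies with $4$ replaced by $2$ in the exponents.

\section{The perimeter at the initial time}

\begin{lem}\label{lem:initial}
Let $\Sigma$ be stationary, and let $X_0$ be smooth and small in $W^{1,\infty}$. Then the solution of \eqref{eq:flow} starting from $X_0$ satisfies $P(\Gamma(t))\to P(\Gamma(0))$ as $t\to0$.
\end{lem}

\begin{proof}
The maps $\Phi_t$ are uniformly Lipschitz, so small neighborhoods of the junctions carry uniformly small area. It is therefore enough to prove convergence of the area near an interior point of a sheet.

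There, for small $t$, $\Gamma(t)$ is the graph of a function $u(t)$ over a fixed ball. We have $|\nabla u|\le\gamma$ with $\gamma$ small, and $u(0)$ is smooth. Put $z=u-u(0)$. Theorem \ref{thm:local} gives
\[
|z|\le Ct^{1/4},\qquad |H|\le Ct^{-1/4},\qquad|\nabla H|\le Ct^{-1/2}.
\]
By the interior estimate for the mean curvature equation, $\|D^2u\|_{L^2}\le Ct^{-1/4}$ on smaller balls. The flow reads $\partial_tu=\dv(A(\nabla u)\nabla H)$, where $A$ is smooth and symmetric and $A(0)=I$. Also $H=-\Delta u+O(\gamma)|D^2u|$. For a cut-off function $\chi\ge0$, two integrations by parts give
\begin{align*}
\frac12\frac d{dt}\int\chi z^2&=\int\chi H\dv(A\nabla z)+O(t^{-1/4})\\
&\le-\int\chi(\Delta u)^2+C\gamma\int\chi|D^2u|^2+Ct^{-1/4}.
\end{align*}
Another integration by parts shows that $\int\chi(|D^2u|^2-(\Delta u)^2)=O(t^{-1/4})$. For small $\gamma$ we conclude that $\int\chi z^2\le Ct^{3/4}$. On a smaller ball, interpolation gives
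\[
\|\nabla z\|^2_{L^2}\le C\|z\|_{L^2}\|z\|_{H^2}\le Ct^{1/8}.
\]
Hence the areas of the graphs converge.
\end{proof}

\end{document}
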